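\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\nc}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\title[Recognition problem for $S^4$; unknotting problem for 2-knots]{The recognition problem for the 4-sphere and the unknotting problem for 2-knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the 4-sphere cannot be recognized algorithmically, in either the PL or the topological category, and that no algorithm decides whether a 2-sphere in $S^4$ is unknotted. Both results are deduced from the existence of a 2-knot whose group has unsolvable word problem.
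\end{abstract}

\maketitle

\section{Introduction}

This paper settles two decision problems about the 4-sphere: that of recognizing it, and that of recognizing the unknot in it.

Manifolds are PL and are given by triangulations, and embedded surfaces are PL and locally flat. As in [G2], CAT stands for either of TOP and PL. The CAT \emph{recognition problem} for a compact 4-manifold $X$ asks for an algorithm that decides whether a given 4-manifold is CAT homeomorphic to $X$. Building on the unsolvability of the word problem for groups [N],[B], Markov [M] proved that there is no such algorithm for $\#_k(S^2\times S^2)$, for some $k$. The value of $k$ was brought down to 14 by Stan'ko [St] (see also [CL]), to 12 by Gordon [G1], to 9 in TOP by Tancer [T], and to 7 in TOP and 9 in PL by Kegel, Li and Ren [KLR]. The best result so far is that of Gordon [G2], who obtained $k=7$ in both categories.

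In all this work the manifolds are boundaries of thickened presentation complexes, and $k$ is at least the excess of relators over generators. To reach $k=0$ in that way one would have to prove that the triviality problem for balanced presentations is unsolvable, which is a long-standing open problem. We reach $k=0$ by a different route, answering [G2, Question 1.2].

\begin{theorem}\label{rec}
The CAT recognition problem for $S^4$ is unsolvable.
\end{theorem}

Dimension 4 was the last open case: $S^n$ can be recognized if $n\le3$ [Ru],[Th], and cannot be if $n\ge5$, by a theorem of S.~P.~Novikov [VKF].

The situation for knots was similar. Whether an $n$-sphere in $S^{n+2}$ is unknotted is decidable for $n=1$ [H] and undecidable for $n\ge3$ [NW],[GGS]. For $n=2$, Gordon [G2] proved undecidability with $\#_7(S^2\times S^2)$ in place of $S^4$. The next theorem answers [G2, Question 1.3].

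\begin{theorem}\label{unknot}
There is no algorithm to decide whether a given 2-sphere in $S^4$ is CAT unknotted.
\end{theorem}

Both theorems extend to every compact connected 4-manifold, and the second to surfaces of every homeomorphism type; see Theorem \ref{general}. They are consequences of the following theorem, which answers a question raised in [GGS] and in [G2, Question 1.5].

\begin{theorem}\label{uswp}
There is a 2-sphere in $S^4$ whose group has unsolvable word problem.
\end{theorem}

Our knot is assembled from twist-spun torus knots by operations performed inside the standard $S^4$, so we never have to identify a homotopy 4-sphere. Essentially only one relation is at our disposal: we join two parallel copies of a 2-knot by a tube, and then give the meridian order 2. Because the twisting numbers are distinct primes, this one relation falls apart into arbitrarily many commutation relations. These have a restricted form. We show in Section 3 that relations of this form suffice for an unsolvable word problem, and we realize them in Section 4.

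Several ingredients come from earlier work. Kanenobu [K2] found that a single relation can act separately on twist-spun summands with coprime twisting numbers, and used this to compute weak unknotting numbers; see also [JKRS]. Amalgamation over finite subgroups in 2-knot groups goes back to Gonz\'alez-Acu\~na and Montesinos [GM], and the groups of satellite 2-knots were studied in [K1]. Section 3 uses Mihailova's fibre product [Mi], and a device from Higman's theory of benign subgroups [Hi]. That Theorem \ref{uswp} implies Theorem \ref{unknot} was shown in [GGS]; we give a short direct proof that also yields Theorem \ref{rec}. We do not settle the triviality problem for balanced presentations.

We write $x^g=g^{-1}xg$ and $[x,y]=x^{-1}y^{-1}xy$, and say that $g$ \emph{inverts} $x$ if $x^g=x^{-1}$. Standard facts about amalgamated products and HNN extensions [LS, Chapter IV] are used freely.

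A \emph{2-knot} is a 2-sphere $K$ in $S^4$. We put $\pi(K)=\pi_1(S^4\setminus K)$ and $\bar\pi(K)=\pi(K)/\nc{\mu^2}$, where $\mu$ is a meridian. The fundamental group of the double branched cover of $K$ has index 2 in $\bar\pi(K)$.

\section{Constructions of 2-knots}

Let $J$ and $K$ be 2-knots, and represent $x\in\pi(J)$ by a simple closed curve in $S^4\setminus J$. This curve is unknotted in $S^4$, so its exterior is a copy of $S^2\times D^2$ containing $J$. Identifying this with a regular neighborhood of $K$ carries $J$ to a new 2-knot, a satellite of $K$. By van Kampen's theorem its group is obtained from $\pi(J)*\pi(K)$ by setting $x$ equal to the meridian of $K$. Its meridian is that of $J$. We say that $K$ has been \emph{attached to $J$ along $x$}.

Next let $K$ be a 2-knot with meridian $t$, and let $w\in\pi(K)$. Take two parallel copies $S^2\times\partial I$ of $K$ in its neighborhood $S^2\times D^2$, where $I\subset\operatorname{Int}D^2$ is a segment, and orient them as the boundary of $S^2\times I$. Modify the straight arc $\{*\}\times I$ by inserting a loop representing $w$, and tube the two spheres together along the resulting arc, compatibly with their orientations. Call the 2-knot so obtained $D(K,w)$.

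\begin{lemma}\label{double}
We have
\[
\bar\pi(D(K,w))=\langle\,\pi(K),\,b\ :\ b^2=1,\ \ t^b=t^{-1},\ \ b^w=bt\,\rangle ,
\]
where $b$ is a meridian. If $w=1$ then $D(K,w)$ is PL unknotted.
\end{lemma}

\begin{proof}
The complement of the two spheres is the union of the exterior of $K$ and the product of $S^2$ with a twice-punctured disk. So its group is $\pi(K)*\langle b\rangle$, with meridians $b$ and $bt$. The tube adds the relation $b^w=bt$, and then $b^2=1$ implies $t^b=t^{-1}$.

If $w=1$ then the arc is homotopic, and hence isotopic, to the straight one. The tube is determined up to isotopy by its core [Bo]. For the straight arc the knot bounds the 3-ball $(S^2\setminus\text{open disk})\times I$.
\end{proof}

By Zeeman [Z], the group of the $p$-twist spin of a classical knot is obtained from the group of that knot by making the $p$th power of a meridian central. For the 2-twist-spun trefoil this gives $\langle t,z: z^3=1,\ z^t=z^{-1}\rangle$. For $p$ odd, the $p$-twist spin of the $(2,p)$ torus knot has group
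\[
P_p=\langle\,t,t'\ :\ tt't\cdots t=t'tt'\cdots t',\ \ [t^p,t']=1\,\rangle ,
\]
where each side of the first relation has $p$ letters. The commutator subgroup of $P_3$ is the quaternion group of order 8.

Put $\Delta=tt't\cdots t$ and $y=\Delta t^{-p}$. Conjugation by $\Delta$ exchanges $t$ and $t'$. Hence $t'=yty^{-1}$, the elements $t^p$ and $y^2$ are central, and $y\in[P_p,P_p]$. There is an automorphism $\sigma$ of $P_p$ inverting $t$ and $t'$. Since $\Delta$ is a palindrome, $\sigma$ inverts $y$.

\begin{lemma}\label{infinite}
If $p\ge5$ then $y^2$ has infinite order in $\bar P_p=P_p/\langle t^p\rangle$.
\end{lemma}

\begin{proof}
The group $\bar P_p$ has a balanced presentation and finite abelianization, so $H_2(\bar P_p)=0$. By the five-term exact sequence, $H_2(\bar P_p/\langle y^2\rangle)$ embeds in $\langle y^2\rangle$. But $\bar P_p/\langle y^2\rangle$ is the $(2,p,p)$ triangle group, which is a cocompact Fuchsian group and so has infinite $H_2$.
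\end{proof}

A \emph{$p$-pair} in a group is the image of $(t,y)$ under a homomorphism from $P_p$. If $(t,y)$ is a $p$-pair and $c$ commutes with $t$ and $y$, then $(tc,y)$ is also a $p$-pair.

\begin{lemma}\label{pair}
Let $(t,y)$ be a $p$-pair.

(1) If $\kappa$ and $\kappa^y$ both commute with $t$, then $\kappa$ commutes with $y$.

(2) If $\beta$ and $\beta^y$ both invert $t$, then $\beta$ inverts $y$; that is, $\beta^y=\beta y^2$.

(3) If $\kappa$ commutes with $t$ and $y$, and $j$ is prime to $p$, then $y\in\langle t,(t^j)^y\kappa\rangle$.

(4) If $p=5$, $\beta$ inverts $t$ and $y$, and $x=t^{-2}yty^{-1}t$, then $\beta^x=\beta y$.
\end{lemma}

\begin{proof}
In (1), $\kappa$ commutes with $t$ and $t'$. In (2), $\beta$ inverts $t$ and $t'$, and so acts as $\sigma$ does. In (3), the given subgroup and the central elements $t^p,\kappa$ together generate $\langle t,y,\kappa\rangle$. So the two groups have the same commutator subgroup, and this contains $y$. In (4), $\beta$ inverts $t'$, and $\beta^x=\beta(x^\beta)^{-1}x=\beta\,tt't^{-4}t't=\beta y$.
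\end{proof}

\begin{lemma}\label{two}
Suppose that $z^3=1$ and $t$ inverts $z$. If $\beta$ and $\beta^z$ both invert $t$, then $\beta$ commutes with $z$.
\end{lemma}

\begin{proof}
Here $\beta$ inverts $t$ and $ztz^{-1}=z^2t$, so $(z^2)^\beta=t^{-1}z^{-2}t=z^2$.
\end{proof}

The next lemma will be used to construct quotients of our knot group.

\begin{lemma}\label{root}
Let $\varepsilon:H\to\{\pm1\}$ be a homomorphism, $x\in\ker\varepsilon$, $p\ge5$ a prime, and $n$ an integer prime to $p$. Then $H$ embeds in a group, to which $\varepsilon$ extends, containing elements $f,y\in\ker\varepsilon$ such that

(1) $f$ has order $p$, $f\notin H$, and $f^h=f^{\varepsilon(h)}$ for all $h\in H$;

(2) $(f^n,y)$ is a $p$-pair, and $y^2=x$;

(3) $y^h=y^{\varepsilon(h)}$ for all $h\in H$ with $x^h=x^{\varepsilon(h)}$.
\end{lemma}

\begin{proof}
The elements $h$ in (3) form a subgroup $C$ containing $x$. Let $C$ act on $\bar P_p$ through $\varepsilon$, with $-1$ acting as $\sigma$. In $\bar P_p\rtimes C$ the element $y^{-2}x$ generates a normal subgroup, which meets $\langle t\rangle\rtimes C$ trivially by Lemma \ref{infinite}. Amalgamate the quotient with $\langle f\rangle\rtimes H$, identifying $\langle t\rangle\rtimes C$ with $\langle f\rangle\rtimes C$ by $t\mapsto f^n$.
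\end{proof}

\section{Towers with unsolvable word problem}

Let $M$ be a product of distinct primes greater than 5. A \emph{tower} over $M$ is a group $\Gamma$ with generators $s,\ell,\lambda_1,\dots,\lambda_r$, whose relations say that $[s,\ell]=1$ and that each \emph{letter} $\lambda_j$ commutes with
\begin{equation}\label{tower}
s^{a_j},\qquad \ell^{c_j},\qquad \big((s\ell)^{a_jc_j}\big)^{\gamma_j},\qquad\text{and}\quad \lambda_i^{\xi_{ij}}\quad(i\in I_j).
\end{equation}
Here $a_j,c_j$ are positive integers with $a_jc_j\mid M$, $I_j\subset\{1,\dots,j-1\}$, $\gamma_j$ is a word in $\ell,\lambda_1,\dots,\lambda_{j-1}$, and $\xi_{ij}$ is a word in $\lambda_1,\dots,\lambda_{j-1}$. The main restriction is that $\lambda_j$ is required to commute with at most one conjugate of each earlier letter.

The elements $s^M$ and $\ell^M$ are central, and we put $\bar\Gamma=\Gamma/\langle s^M,\ell^M\rangle$. Killing the letters retracts $\bar\Gamma$ onto $C=\langle s,\ell\rangle\cong\Z_M^2$.

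Fix a finite presentation of a group $G_0$ with unsolvable word problem [N],[B].

\begin{proposition}\label{undecidable}
There is a tower $\Gamma$, and an algorithm that takes a word $W$ in the generators of $G_0$ and produces a word $\Omega_W$ representing an element of $[\Gamma,\Gamma]$, such that

(1) if $W=1$ in $G_0$ then $\Omega_W=1$ in $\Gamma$;

(2) if $W\ne1$ in $G_0$ then $\Omega_W\ne1$ in $\bar\Gamma$.
\end{proposition}

\begin{proof}
Let $F$ be the free group on the generators $g_1,\dots,g_d$ of $G_0$, and $F_n$ the free group on $x_1,\dots,x_n$. Define $\phi,\phi':F\to F_5$ by $\phi(g_i)=[x_1^i,x_2]$ and $\phi'(g_i)=[x_3^i,x_4]$. List as $R_5,R_6,\dots,R_{n_0}$ the words
\[
[x_i,x_j]\ \ (i=1,2;\ j=3,4),\qquad [x_5,\phi(g_i)\phi'(g_i)]\ \ (1\le i\le d),\qquad [x_5,\phi(S)],
\]
where $S$ runs over the relators of $G_0$. Each $R_n$ has the form $[x_j,\xi]$ with $\xi\in F_5$. Choose distinct primes $m_1,\dots,m_{n_0+1}>\max(5,d)$, and let $M$ be their product. Put
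\[
\omega_5=[x_5,\phi(W)],\qquad \omega_{n+1}=[x_{n+1},\omega_n]\in F_{n+1}.
\]

Let $L\le F\times F$ be generated by the $(g_i,g_i)$ and the $(S,1)$. Then $(W,1)\in L$ if and only if $W=1$ in $G_0$ [Mi]. So if $W=1$ in $G_0$ then $\omega_5\in\nc{R_5,\dots,R_{n_0}}$. On the other hand, $\phi\times\phi'$ embeds $F\times F$ in $P=(\Z_{m_1}*\Z_{m_2})\times(\Z_{m_3}*\Z_{m_4})$, and
\[
G_1=\langle x_1,\dots,x_5: x_1^{m_1},\dots,x_5^{m_5},R_5,\dots,R_{n_0}\rangle=P*_L(L\times\Z_{m_5}).
\]
So if $W\neq1$ in $G_0$ then $\omega_5\ne1$ in $G_1$.

\smallskip
\emph{The tower.} Choose $e_i$ with $e_i\equiv1\pmod{m_i}$ and $e_i\equiv0\pmod{M/m_i}$, and put $s_i=s^{e_i}$, $\ell_i=\ell^{e_i}$. We list the letters in order, with their data from \eqref{tower}; when $\gamma$ is not mentioned it is 1. The first letters are $\alpha_1,\dots,\alpha_5$, where $\alpha_i$ has $(a,c)=(m_i,1)$. Then for $n=5,\dots,n_0$ in turn we add the following letters, which make up \emph{stage $n$}.

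(i) For $i\le n$, a letter $\alpha_i'$ with $(a,c)=(1,m_i)$, commuting with $\alpha_1,\dots,\alpha_n$.

(ii) For $i\le n$, a letter $h_i$ with $(a,c)=(1,1)$ and $\gamma=\alpha_i\alpha_i'$.

(iii) A letter $\alpha_{n+1}$ with $(a,c)=(m_{n+1},1)$, commuting with $\alpha_i^{h_i}$ and $(\alpha_i')^{h_i}$ for $i\le n$, and with $\gamma=\alpha_j\alpha_j'\,\xi(\mu')$, where $R_n=[x_j,\xi]$.

The letters $\alpha_i'$ and $h_i$ are new at each stage. We have written
\[
\mu_i=s_i^{\alpha_i},\qquad \mu_i'=\ell_i^{\alpha_i'},
\]
and $\xi(\mu')$ denotes the result of substituting $\mu'_i$ for each $x_i$ in $\xi$. Define $\Omega_W=\omega_{n_0+1}(\mu)$.

\smallskip
\emph{Proof of (1).} Consider stage $n$, and let $i\le n$. Both $\ell$ and $\alpha_i'$ commute with $s,\alpha_1,\dots,\alpha_n$. So $\mu_i'$ commutes with $\mu_1,\dots,\mu_n$, and
\[
\mu_i\mu_i'=(s_i\ell_i)^{\alpha_i\alpha_i'} .
\]
Thus $h_i$ commutes with $\mu_i\mu_i'$, as well as with $s$ and $\ell$. It follows that $\mu_i\mu_i'$ lies in the subgroup generated by $s_i$, $\ell_i$, $\alpha_i^{h_i}$ and $(\alpha_i')^{h_i}$, and therefore commutes with $\alpha_{n+1}$. By (iii), $\alpha_{n+1}$ also commutes with $(s_j\ell_j)^\gamma=\mu_j(\mu_j')^{\xi(\mu')}$, and hence with $R_n(\mu')$.

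Now let $\omega$ lie in the normal closure of $R_n$ in $F_n$. The subgroup generated by $R_n(\mu')$ and the $\mu_i\mu_i'$ contains $\omega(\mu')$ and $\omega(\mu)\omega(\mu')$. So $\alpha_{n+1}$ commutes with $\omega(\mu)$. So does $s_{n+1}$, since it commutes with $s,\alpha_1,\dots,\alpha_n$. Therefore
\begin{equation}\label{step}
[\mu_{n+1},\omega(\mu)]=1.
\end{equation}

Let $\mathcal K_n$ be the kernel of the map $F_n\to\Gamma$, $x_i\mapsto\mu_i$, and suppose $W=1$ in $G_0$. We claim that $\omega_n$ lies in the normal closure in $F_n$ of $\mathcal K_n\cup\{R_n,\dots,R_{n_0}\}$. This holds for $n=5$. If it holds for $n$, then $\omega_n$ is congruent, modulo $\mathcal K_n$ and $R_{n+1},\dots,R_{n_0}$, to some $\omega$ as above, and \eqref{step} gives the claim for $n+1$. For $n=n_0+1$ the claim says that $\Omega_W=1$.

\smallskip
\emph{Proof of (2).} We construct, one letter at a time, a group $H\supset C$ in which the relations of the tower hold, together with a retraction $H\to C$ that kills the letters. We use the following observation.

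\smallskip
$(*)$ Let $A\le H$. Suppose that $c\in C$ has prime order $m$, commutes with $A$, and is not in the image of $A$ under the retraction. Suppose that $\nu$ is killed by the retraction, commutes with $A$ and $c$, and satisfies $\nu^m=1$. Then some HNN extension of $H$ has a stable letter that centralizes $A$ and conjugates $c$ to $c\nu$, and the retraction extends so as to kill this letter.

\smallskip
Indeed, $A\times\langle c\rangle$ and $A\times\langle c\nu\rangle$ are isomorphic, compatibly with the retraction.

Before stage $n$ we will have $\mu_i=s_i\nu_i$ for $i\le n$, where the $\nu_i$ commute with $C$, are killed by the retraction, and satisfy $\nu_i^{m_i}=1$, $R_5(\nu)=\dots=R_{n_0}(\nu)=1$ and $\omega_n(\nu)\ne1$. To begin, take $C\times G_1$, with $\nu_i=x_i$, and adjoin $\alpha_1,\dots,\alpha_5$ by $(*)$ with $A=\langle s^{m_i},\ell\rangle$ and $c=s_i$.

For stage $n$, let $N=\langle\nu_1,\dots,\nu_n\rangle$, and take the direct product of $H$ with a copy $N'=\langle\nu_1',\dots,\nu_n'\rangle$ of $N$. Adjoin the $\alpha_i'$ by $(*)$, with $A=\langle s,\ell^{m_i},\alpha_1,\dots,\alpha_n\rangle$, $c=\ell_i$ and $\nu=\nu_i'$. Call the result $H_1$. In it
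\[
\mu_i'=\ell_i\nu_i',\qquad (s\ell)^{\alpha_i\alpha_i'}=s\ell\,\nu_i\nu_i' .
\]
Put
\[
K=\langle C,\nu_1\nu_1',\dots,\nu_n\nu_n'\rangle,\qquad K_i=\langle C,\nu_i\nu_i'\rangle,\qquad E_i=\langle C,\alpha_i,\alpha_i'\rangle .
\]
Then $K_i\le K\cap E_i$. Also $K\cap N=1$, because $K$ is the product of $C$ and the diagonal of $N\times N'$.

Form $K^*$ from $K$ by amalgamating, for each $i$, a copy $E_i^*$ of $E_i$ along $K_i$, and let $H_2=H_1*_KK^*$. Adjoin stable letters $h_i$ that conjugate $E_i$ to $E_i^*$ by the given isomorphisms. Then $h_i$ centralizes $K_i$, so the relations (ii) hold. The retraction extends to all these groups. Next, amalgamate with $K^*\times\langle\nu_{n+1}\rangle$ along $K^*$, where $\nu_{n+1}$ has order $m=m_{n+1}$. Since $H_1\cap K^*=K$, the element $\nu_{n+1}$ commutes with no non-trivial element of $N$. So $\omega_{n+1}(\nu)\ne1$.

Finally, adjoin $\alpha_{n+1}$ by $(*)$, with $c=s_{n+1}$, $\nu=\nu_{n+1}$ and
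\[
A=\langle\,s^m,\ \ell,\ \alpha_i^{h_i},\ (\alpha_i')^{h_i},\ \nu_i\nu_i'\ :\ i\le n\,\rangle\le K^* .
\]
Since $R_n(\nu')=1$, the word $\xi(\mu')$ commutes with $s\ell\,\nu_j\nu_j'$. Hence $((s\ell)^m)^\gamma=(s\ell)^m(\nu_j\nu_j')^m\in A$, and the relations (iii) hold. This completes stage $n$.

We end with a homomorphism $\bar\Gamma\to H$. As $\omega_{n_0+1}$ is a commutator and $C$ commutes with the $\nu_i$, it takes $\Omega_W$ to $\omega_{n_0+1}(\nu)\ne1$.
\end{proof}

\section{A 2-knot group with unsolvable word problem}

\begin{proposition}\label{realize}
For every tower $\Gamma$ there are a 2-knot $K$ and a homomorphism $\varphi:\Gamma\to\bar\pi(K)$ such that every element of $[\Gamma,\Gamma]\cap\ker\varphi$ is trivial in $\bar\Gamma$.
\end{proposition}

We first define $K$, and then prove the proposition in three lemmas.

Keep the notation of \eqref{tower}. Choose distinct primes $q_1,\dots,q_r$ not dividing $30M$, and put $Q=Mq_1\cdots q_r$. Choose further distinct primes, not dividing $30Q$: one prime $p_0$, and two primes $p_d',p_d''$ for each positive divisor $d$ of $Q$. Let $k$ be the product of these further primes, and put $N=10kQ$.

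Start from the unknot, with group $\langle t\rangle$, and attach one twist-spun knot for each generator in the following list.
\begin{center}
\begin{tabular}{c|c|c}
generator & prime & attached along\\ \hline
$y_0$ & $p_0$ & $t$\\
$y''_d\quad(d\mid Q)$ & $p''_d$ & $t$\\
$y'_d\quad(d\mid Q)$ & $p'_d$ & $t^{2d}$\\
$z$ & $2$ & $t^Q$\\
$y_r,\dots,y_1$ & $q_r,\dots,q_1$ & $t^{a_r},\dots,t^{a_1}$\\
$y_*$ & $5$ & $t$
\end{tabular}
\end{center}
For $z$ we use the 2-twist-spun trefoil, and for an odd prime $p$ the knot with group $P_p$. The result is a 2-knot $K_0$ with meridian $t$. Its group is generated by $t$ and the listed generators. The relations say that $z^3=1$, that $t^Q$ inverts $z$, and that $(t^n,y)$ is a $p$-pair whenever $y$ has odd prime $p$ and is attached along $t^n$.

For such a $y$, choose $e\equiv n\pmod p$ divisible by $N/p$, and put $\tau(y)=t^e$. Then $(\tau(y),y)$ is a $p$-pair. Put $\tau(z)=t^{N/2}$, which inverts $z$. A generator with prime $p$ that is attached along $t^n$ commutes with $t^{np}$. Consequently:

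\smallskip
$(\dagger)$ For each listed generator, its element $\tau$ commutes with all the other generators, except that $\tau(z)$ need not commute with the $y_d'$, and $\tau(y_j)$, $1\le j\le r$, need not commute with the $y'_d$ or with $z$.

\smallskip
Put
\[
\delta=y_0^2,\qquad v_d=(y_d'')^2,\qquad u_d=(y_d')^2,\qquad \ell_*=y_*^{-2}.
\]
Then $\delta$, $v_d$ and $\ell_*$ commute with $t$, and $u_d$ commutes with $t^{2d}$. The homomorphism $\varphi$ will be given by
\begin{equation}\label{subst}
s\mapsto t^{2k},\qquad \ell\mapsto\ell_*^2,\qquad \lambda_j\mapsto y_j^2,
\end{equation}
and we read the words $\gamma_j$ and $\xi_{ij}$ in $\pi(K_0)$ by this substitution.

Call the generators $y_d''$, $y_d'$ and $y_1,\dots,y_r$ \emph{active}. With $d_j=q_ja_jc_j$, assign to them the words
\[
g(y_d'')=u_d,\qquad g(y_d')=zy_*,\qquad g(y_j)=v_{d_j}\,\gamma_j\ y_*^{v_{c_j}}\prod_{i\in I_j}y_i^{\xi_{ij}} .
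\]
Let $\rho$ be the product of the elements $g(y)\,y\,g(y)^{-1}$, for $y$ active, in the reverse of the order of the list. Thus $\rho$ begins with the product $\rho_1$ of the factors belonging to $y_1,\dots,y_r$. Put
\[
x=t^{-2}y_*ty_*^{-1}t,\qquad w_2=y_*t^{(1-k)/2},\qquad w_1=xzx^{-1}w_2,\qquad w=y_0^{\rho}\,w_1 .
\]
Define $K=D(K_0,w)$ and $G=\bar\pi(K)$. By Lemma \ref{double}, $G$ is obtained from $\pi(K_0)$ by adjoining an involution $b$ that inverts $t$, and imposing the single relation $b^w=bt$.

\begin{lemma}\label{peel}
The following hold in $G$.

(1) $\delta=t^k\ell_*$.

(2) Each active generator $y$ commutes with $\delta^{g(y)}$.

(3) $z$ commutes with $y_*$.
\end{lemma}

\begin{proof}
We remove the generators from the relation $b^w=bt$ in the order of the list, using $(\dagger)$ at each step.

The relation says that $(b^{\rho^{-1}})^{y_0}=(bt)^{w_1^{-1}\rho^{-1}}$. Both $\rho$ and $w_1$ commute with $\tau(y_0)$, while $b$ and $bt$ invert it. By Lemma \ref{pair}(2) the left side equals $b^{\rho^{-1}}\delta$. Hence
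\[
\delta^\rho=\Theta,\qquad\text{where}\quad \Theta=b\,(bt)^{w_1^{-1}} .
\]

Suppose in general that $\delta^{\rho'gyg^{-1}}=\Theta$, where $y$ is active, $g=g(y)$, and $\tau(y)$ commutes with $\rho'$, $g$ and $\Theta$. Lemma \ref{pair}(1), applied to $\kappa=\delta^{\rho'g}$, then shows that
\begin{equation}\label{delete}
y\text{ commutes with }\Theta^g,\qquad\text{and}\qquad \delta^{\rho'}=\Theta .
\end{equation}
This applies successively to all the $y_d''$ and $y_d'$. Indeed, $w_1$ commutes with their elements $\tau$, so $\Theta$ is a product of two elements inverting $\tau$. Moreover, the only occurrences of the generator in question in $\rho'$ and $g$ are through $v_d$, which commutes with $t$. We are left with $\delta^{\rho_1}=\Theta$, that is,
\[
\big((b\delta^{\rho_1})^x\big)^z=(bt)^{w_2^{-1}x}.
\]

The elements $\rho_1$, $x$ and $w_2$ are words in $t$, $y_*$, $y_1,\dots,y_r$ and the $v_d$, so they commute with $\tau(z)$, as does $\delta$. By Lemma \ref{two}, $z$ commutes with $(b\delta^{\rho_1})^x$. Hence $\Theta=\delta^{\rho_1}=b\,(bt)^{w_2^{-1}}$. This expression shows that $\Theta$ commutes with $\tau(y_1),\dots,\tau(y_r)$. So \eqref{delete} applies successively to $y_r,\dots,y_1$, and we conclude that $\delta^{\rho_1}=\Theta=\delta$. This proves (2).

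Put $\beta=b\delta$, which inverts $t$. The relation now reads $\beta^{w_2}=bt$, or $\beta^{y_*}=bt^k$. By Lemma \ref{pair}(2), $\beta$ inverts $y_*$, and $b\delta y_*^2=bt^k$. This is (1).

Finally, $z$ commutes with $\beta^x$, which equals $\beta y_*$ by Lemma \ref{pair}(4). It also commutes with $\tau=\tau(y_*)$, and hence with $\tau^{\beta y_*}=(\tau^{-1})^{y_*}$. Now (3) follows from Lemma \ref{pair}(3).
\end{proof}

\begin{lemma}\label{hom}
The substitution \eqref{subst} defines a homomorphism $\varphi:\Gamma\to G$.
\end{lemma}

\begin{proof}
Write $\tau(y_*)=t^e$. By Lemma \ref{peel}, $\delta^e=t^{ke}\ell_*^e$ commutes with $z$, and $y_d'$ commutes with $(\delta^e)^{zy_*}=(t^{ke})^{y_*}\ell_*^e$. It also commutes with $t^e$, and so with $y_*$, by Lemma \ref{pair}(3). Hence $u_d$ commutes with $\ell_*$ and $t^{2d}$, and therefore with $\delta^{2d}$. Since $v_d$ commutes with $\delta^{u_d}$ and with $t$, we get
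\begin{equation}\label{vd}
[v_d,\delta^{2d}]=[v_d,\ell_*^{2d}]=1 .
\end{equation}

Write $g(y_j)=v_{d_j}\gamma_jz_1\cdots z_m$, where $z_1=y_*^{v_{c_j}}$ and $z_2,\dots,z_m$ are the $y_i^{\xi_{ij}}$. Let $Z$ be the centralizer of $y_j$. We show by induction on $j$ that
\begin{equation}\label{strip}
z_1,\dots,z_m\in Z\qquad\text{and}\qquad(\delta^{2d_j})^{\gamma_j}\in Z .
\end{equation}
By \eqref{vd}, $z_1\in Z$ implies $\ell_*^{2c_j}\in Z$. So we may assume that $\ell_*^{2M}$ commutes with $y_1,\dots,y_{j-1}$.

By Lemma \ref{peel}(2) and \eqref{vd}, $(\delta^{2d_j})^{\gamma_jz_1\cdots z_h}\in Z$ when $h=m$. Suppose that this holds for some $h\ge1$. Write $z_h=y^\xi$, where $y$ is $y_*$ or some $y_i$, and let $\tau=\tau(y)=t^e$. Then $e$ is divisible by $2Mq_j$. It follows that $\tau$ commutes with $y_j$, with $\gamma_j$, with $\xi$ and with $z_1,\dots,z_{h-1}$, and that $\ell_*^e$ commutes with $\gamma_j,z_1,\dots,z_h$. Hence $Z$ contains $\tau$ and
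\[
(\delta^e)^{\gamma_jz_1\cdots z_h}=(\tau^k)^{z_h}\,\ell_*^e .
\]
Now $(\tau,z_h)=(\tau^\xi,y^\xi)$ is a $p$-pair, where the prime $p$ of $y$ does not divide $k$. So $z_h\in Z$ by Lemma \ref{pair}(3), and we may replace $h$ by $h-1$. This proves \eqref{strip}.

Thus $y_j^2$ commutes with $t^{a_j}$, with $\ell_*^{2c_j}$, and with $(y_i^2)^{\xi_{ij}}$ for $i\in I_j$. It also commutes with $(\delta^{2d_j})^{\gamma_j}$ and with $\delta^{2M}=(\delta^{2M})^{\gamma_j}$. As $\gcd(d_j,M)=a_jc_j$ and $s\ell\mapsto\delta^2$, all the relations \eqref{tower} hold.
\end{proof}

The elements $v_d$ are what keeps these relations from collapsing the group. They allow $y_j$ to commute with a conjugate of $\delta$ without commuting with the power of $t$ that acts on it. The next lemma makes this precise, and completes the proof of Proposition \ref{realize}.

\begin{lemma}\label{model}
There are a group $H\supset\bar\Gamma$ and a homomorphism $G\to H$ whose composition with $\varphi$ agrees on $[\Gamma,\Gamma]$ with the quotient map $\Gamma\to\bar\Gamma$.
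\end{lemma}

\begin{proof}
We build $H$ by successive enlargements, giving elements of $H$ the names of the elements of $G$ that will map to them. The element called $t$ will change as we proceed. Suppose that $t^n$ commutes with an element $c$. To \emph{adjoin $y$ with $y^2=c$} will mean to apply Lemma \ref{root} to $c$, with the prime $p$ and exponent $n$ listed for $y$, and then to replace $t$ by $tf$. Afterwards $(t^n,y)$ is a $p$-pair, and the pairs made earlier remain pairs. The character $\varepsilon$ is trivial until Step 5.

\smallskip
\emph{Step 1.} Let $\Lambda_0=\Z_Q^3\rtimes S_3$, where $S_3$ permutes the basis $\epsilon_1,\epsilon_2,\epsilon_3$. Put $\theta=\epsilon_3(12)$, and let $z$ be the 3-cycle with $\theta^z=\epsilon_1(23)$. Then $\theta^Q=(12)$ inverts $z$. For $d\mid Q$, the subgroup
\[
L_d=\langle\theta^{2d},\theta^z\rangle=\langle\epsilon_1,\epsilon_2^d,\epsilon_3^d,(23)\rangle
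\]
meets $\langle\theta\rangle$ in $\langle\theta^{2d}\rangle$. Let $\Lambda$ be obtained from $\Lambda_0$ by adjoining stable letters $u_d$ centralizing $L_d$. Then $T_d=\langle\theta,\theta^{u_d}\rangle$ is the free product of two cyclic groups amalgamated along $\langle\theta^{2d}\rangle$. So there is a homomorphism $\psi_d:T_d\to\Z_d$ with $\psi_d(\theta)=0$ and $\psi_d((\theta^k)^{u_d})=1$.

\smallskip
\emph{Step 2.} Start with $H=\bar\Gamma\times\langle\ell'\rangle\times\langle\nu\rangle\times\Lambda$, where $\ell'$ has order $Q/M$ and $\nu$ has order $Q$. Choose $s_*\in\langle s\rangle$ with $s_*^{2k}=s$, and put $t=s_*\theta$ and $\ell_*=\ell^{(M+1)/2}\ell'$. Adjoin $y_1,\dots,y_r$ in this order, with $y_j^2=\lambda_j$, and let $f_1,\dots,f_r$ be the accompanying elements $f$.

Now $t=t_1\theta$, where $t_1=s_*f_1\cdots f_r$. The elements $t_1,\ell_*,\nu$ form a basis of a group $A\cong\Z_Q^3$, and $A\times\Lambda\le H$. Put
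\[
\delta_1=t_1^k\ell_*,\qquad \delta'=\delta_1\theta^k .
\]

\smallskip
\emph{Step 3.} For $d\mid Q$, choose $e_d$ with $e_d\equiv1\pmod d$ and $e_d\equiv0\pmod{Q/d}$. Put $\eta_d=(\delta_1^{-1}\nu)^{e_d}$, which has order $d$. The formulas
\[
t_1\mapsto t_1,\qquad \ell_*\mapsto\ell_*\eta_d,\qquad h\mapsto\eta_d^{-\psi_d(h)}h\quad(h\in T_d)
\]
define an embedding $\langle t_1,\ell_*\rangle\times T_d\to A\times T_d$. Adjoin a stable letter $v_d$ inducing it. Then $v_d$ commutes with $t$ and with $(\delta')^{u_d}$, and
\begin{equation}\label{vmodel}
(\delta')^{v_d}=\delta'\eta_d\in\langle\delta_1^d,\nu,\theta\rangle,\qquad
\ell_*^{v_d}=\ell_*\eta_d\in\langle\ell_*^d,t_1^{Q/d},\nu\rangle .
\end{equation}

\smallskip
\emph{Step 4.} Adjoin the $y_d'$ with $(y_d')^2=u_d$, and the $y_d''$ with $(y_d'')^2=v_d$.

\smallskip
\emph{Step 5.} Let $A'$ be the abelian group generated by $A$ and the elements $f$ of Step 4. The subgroup $A'\times\Lambda_0$ has an automorphism of order 2 that inverts $A'$ and the $\epsilon_i$ and fixes $S_3$. Amalgamate $H$ with the corresponding semidirect product. This adjoins an involution $\beta$ that inverts $t$ and $\ell_*$ and commutes with $z$. Let $\varepsilon$ be $-1$ on $\beta$ and $1$ on the previous group.

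Adjoin $y_*$ with $y_*^2=\ell_*^{-1}$, and call the accompanying element $f_*$. Put $\delta=t^k\ell_*$, and adjoin $y_0$ with $y_0^2=\delta$. By Lemma \ref{root}, $\beta$ inverts $y_*$, $y_0$ and the final $t$. All the elements $f$ introduced after Step 2, other than $f_*$, have order dividing $k$. So $\delta=t^k\ell_*$ still holds for the final $t$, and
\[
\delta=\delta'f_*^k .
\]

This completes the construction of $H$. The relations of $\pi(K_0)$ hold in $H$. We claim that each active $y$ commutes with $\delta^{g(y)}$. Recall that $f_*$ commutes with everything constructed in Steps 1--4. By Lemma \ref{root}(3), any such element that commutes with $\ell_*$ also commutes with $y_*$.

Since $v_d$ commutes with $(\delta')^{u_d}$, so does $y_d''$. This proves the claim for $y_d''$.

Since $u_d$ commutes with $(\delta')^z$ and $\ell_*$, so does $y_d'$. Hence $y_d'$ commutes with $\delta^z$ and $y_*$, which proves the claim for $y_d'$.

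The element $y_j$ commutes with $\ell'$, $\nu$, $\theta$, the $f_i$ for $i\ne j$, and every element of $\bar\Gamma$ that commutes with $\lambda_j$. Now $\delta_1^{d_j}$ is a product of powers of $(s\ell)^{a_jc_j}$, of $\ell'$, and of the $f_i$ with $i\neq j$. Also, the value of $\gamma_j$ under \eqref{subst} differs from its value in $\bar\Gamma$ by a power of $\ell'$. So \eqref{vmodel} and \eqref{tower} show that $y_j$ commutes with $\delta^{v_{d_j}\gamma_j}$.

It remains to see that $y_j$ commutes with the other factors of $g(y_j)$. Since $a_jq_j$ divides $Q/c_j$, \eqref{vmodel} shows that $y_j$ commutes with $\ell_*^{v_{c_j}}$, and hence with $y_*^{v_{c_j}}$. For $i\in I_j$, the element $\lambda_j$ commutes with $\lambda_i^{\xi_{ij}}$. By Lemma \ref{root}(3) for $y_i$, it commutes with $y_i^{\xi_{ij}}$. By Lemma \ref{root}(3) for $y_j$, so does $y_j$. This proves the claim.

It follows that $\rho$ commutes with $\delta$, and hence with $y_0$. Put $b=\beta\delta^{-1}$. This is an involution inverting $t$ and $y_0$, so conjugation by $y_0^\rho=y_0$ takes $b$ to $by_0^2=\beta$. Next, $z$ commutes with $\beta$ and $y_*$, and hence with $\beta^x=\beta y_*$. So $xzx^{-1}$ commutes with $\beta$. Finally $\beta^{y_*}=b\delta\ell_*^{-1}=bt^k$, so $\beta^{w_2}=bt$. Thus $b^w=bt$, and we have a homomorphism $G\to H$.

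Its composition with $\varphi$ takes $\lambda_j$ to $\lambda_j$, $\ell$ to $\ell(\ell')^2$, and $s$ to $s(\theta f_1\cdots f_rf_*)^{2k}$. The extra factors commute with each other and with $\bar\Gamma$, so they cancel on $[\Gamma,\Gamma]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{uswp}]
Apply Proposition \ref{realize} to the tower of Proposition \ref{undecidable}, and put $G=\bar\pi(K)$ and $\zeta_W=\varphi(\Omega_W)\in[G,G]$. Then $\zeta_W=1$ if and only if $W=1$ in $G_0$.

Attach $K$ to the 3-twist-spun trefoil along the element of order 2 in its quaternion commutator subgroup. This gives a 2-knot $J$. The meridian $b$ has order 2 in $G$, since $H_1(G)\cong\Z_2$. So
\begin{equation}\label{wrap}
\pi(J)=P_3*_{\langle b\rangle}G .
\end{equation}
In particular $G$ embeds in $\pi(J)$, which therefore has unsolvable word problem.
\end{proof}

\section{Unknotting 2-spheres and recognizing $S^4$}

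Let $J$ be the knot just constructed, with meridian $\mu\in P_3$. For each word $W$ put
\[
J_W=D(J,[\mu,\zeta_W]),
\]
and let $\Sigma_W$ be the double cover of $S^4$ branched along $J_W$.

These can be triangulated effectively from $W$. Indeed, we may fix a triangulation of $S^4$ in which the two parallel copies of $J$, the straight arc, and loops representing generators of $\pi(J)$ are subcomplexes. Given $W$, we write down the word $[\mu,\zeta_W]$, push the corresponding path to an embedded arc in a subdivision, and construct the tube and the branched cover.

\begin{proposition}\label{dichotomy}
(1) If $W=1$ in $G_0$ then $J_W$ is PL unknotted, and $\Sigma_W$ is PL homeomorphic to $S^4$.

(2) If $W\ne1$ in $G_0$ then $\pi(J)$ embeds in $\bar\pi(J_W)$.
\end{proposition}

\begin{proof}
(1) Here $\zeta_W=1$, so Lemma \ref{double} applies.

(2) Put $w=[\mu,\zeta_W]$. As $\zeta_W$ is a non-trivial element of $[G,G]$, it does not lie in the amalgamated subgroup of \eqref{wrap}. Neither does any non-zero power of $\mu$. By the normal form theorem, $E=\langle\mu,\mu^{\zeta_W}\rangle$ is free of rank 2, and $\{\mu,w\}$ is a basis of it. By Lemma \ref{double}, $\bar\pi(J_W)$ is obtained from $\pi(J)$ by adjoining a new generator $c$ with the relations
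\[
c^2=1,\qquad \mu^c=\mu^{-1},\qquad w^c=w\mu^{-1},
\]
the last being a rewriting of $c^w=c\mu$. The assignment $\mu\mapsto\mu^{-1}$, $w\mapsto w\mu^{-1}$ is an automorphism of $E$ of order 2. Hence $\bar\pi(J_W)=\pi(J)*_E(E\rtimes\Z_2)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{rec} and \ref{unknot}]
If $W\ne1$ in $G_0$ then $\bar\pi(J_W)$ is infinite, so $J_W$ is TOP knotted and $\pi_1(\Sigma_W)\ne1$. Together with Proposition \ref{dichotomy}(1), this shows that in either category
\[
J_W\text{ is unknotted}\iff W=1\text{ in }G_0\iff\Sigma_W\cong S^4 .
\]
The middle condition is undecidable.
\end{proof}

We end with the extension to other manifolds and surfaces. The argument is that of [G2], which proves the same statements after connected sum with $\#_7(S^2\times S^2)$. A closed connected surface in a 4-manifold $X$ is CAT \emph{unknotted} if it is CAT isotopic to a standard unknotted surface in a ball. Its complement then has fundamental group $\Z*\pi_1(X)$ or $\Z_2*\pi_1(X)$.

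\begin{theorem}\label{general}
Let $X$ be any compact connected PL 4-manifold.

(1) The CAT recognition problem for $X$ is unsolvable.

(2) For each homeomorphism type of closed connected surface, there is no algorithm to decide whether a given surface of that type in $X$ is CAT unknotted.
\end{theorem}

\begin{proof}
(1) If $W=1$ in $G_0$ then $X\#\Sigma_W$ is PL homeomorphic to $X$. Otherwise its fundamental group has larger rank than $\pi_1(X)$, by Grushko's theorem.

(2) Let $F\subset S^4$ be a standard unknotted surface of the given type, and place $J_W\#F$ in a ball in $X$. If $W=1$ in $G_0$ this surface is PL unknotted. In general, the group of its complement is $\pi(J_W)*\pi_1(X)$ if $F$ is orientable, and $\bar\pi(J_W)*\pi_1(X)$ if not. When $W\ne1$ in $G_0$ the first factor is not cyclic, by Proposition \ref{dichotomy}(2). By Grushko's theorem the group then has larger rank than that of an unknotted surface, so the surface is TOP knotted.
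\end{proof}

\end{document}
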